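\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\mathbf e}
\newcommand{\M}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cEll}{\mathcal{E}\ell\ell}
\newcommand{\g}{\mathsf g}
\newcommand{\sN}{\mathsf N}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sq}{\mathsf q}
\newcommand{\vv}{\mathbf v}
\newcommand{\uu}{\mathbf u}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
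\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\covol}{covol}

\title[Elliptic genera of Higgs bundle moduli spaces]{Mirror symmetry for the elliptic genera of Higgs bundle moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H60; Secondary 14J33, 58J26, 14K10}
\keywords{Higgs bundle, Langlands duality, elliptic genus, abelian fibration, fixed points, Prym variety}

\begin{document}

\begin{abstract}
Let $G$ be a connected semisimple complex Lie group. We prove that, on a compact Riemann surface of genus at least two, the moduli spaces of topologically trivial Higgs bundles for $G$ and for its Langlands dual have the same $\C^*$-equivariant elliptic genus. For $\SL(n,\C)$ and $\PGL(n,\C)$ we also prove the elliptic analogue of the Hausel--Thaddeus conjecture, in every rank and for all coprime degrees. The main ingredient is a formula for the elliptic class of a Calabi--Yau abelian fibration which involves only the smooth fibres, and which is invariant under passing to the dual fibration.
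\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact Riemann surface of genus $g\ge2$, and let $\Gamma$ be the $n$-torsion subgroup of its Jacobian. Narasimhan and Ramanan \cite{NR} identified the stable bundles of rank $n$ fixed by an element of $\Gamma$ with direct images from an \'etale cover, and they used these fixed points to study the $\chi_y$-genus of the moduli space. The corresponding loci for Higgs bundles govern mirror symmetry. For $d$ prime to $n$, let $\M^d$ be the smooth moduli space of stable Higgs bundles of rank $n$ with fixed determinant of degree $d$ and traceless Higgs field. Hausel and Thaddeus \cite{HT} conjectured that its Hodge numbers are the twisted stringy Hodge numbers of the $\PGL(n,\C)$-moduli space $\M^e/\Gamma$. This was proved by Groechenig--Wyss--Ziegler \cite{GWZ}, and again in \cite{LW,MS}. A cohomological conjecture for all semisimple groups is formulated in \cite{BDIKP}.

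Stringy Hodge numbers involve one element of $\Gamma$ at a time. The orbifold elliptic genus involves the fixed points of pairs of elements, hence of non-cyclic subgroups. Such loci are described by the Prym--Narasimhan--Ramanan construction of Barajas and Garc\'ia-Prada \cite{BG}, extended to Higgs bundles in \cite{BBG}. According to \cite{BJSV,HMS}, $S$-duality identifies the sigma models whose targets are the Higgs moduli spaces of Langlands dual groups, so their elliptic genera ought to agree. See \cite{HL} for a related gauge-theoretic index. However, the elliptic genus is not determined by Hodge numbers and is not additive over stratifications, so the methods above do not apply to it. Our aim is to prove this prediction.

For a connected semisimple complex group $G$, let $\M(G)$ be the moduli space of topologically trivial semistable $G$-Higgs bundles on $X$. This variety is singular and non-compact. We write $\Ell(\M(G))$ for its two-variable elliptic genus in the sense of Borisov--Libgober \cite{BL1,BL2}, taken equivariantly for the scaling of the Higgs field (Section \ref{s-langlands}).

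\vspace{5pt}
{\bf Theorem A} (Theorem \ref{th-G}). {\it For every connected semisimple $G$ with Langlands dual $G^\vee$,
$$\Ell(\M(G))=\Ell(\M(G^\vee)).$$}

This includes the pair $\Sp(2n,\C)$, $\SO(2n+1,\C)$. To state the result in non-zero degree, let $\Ell^{\gamma_1,\gamma_2}(\M^e)$ be the contribution to the orbifold elliptic genus of the common fixed locus of $\gamma_1,\gamma_2\in\Gamma$, and let $\langle\gamma_1,\gamma_2\rangle$ be the Weil pairing.

\vspace{5pt}
{\bf Theorem B} (Theorem \ref{th-SL}). {\it For every $n\ge2$ and all $d,e,j$ prime to $n$,
$$\Ell(\M^d)=\frac1{|\Gamma|}\sum_{\gamma_1,\gamma_2\in\Gamma}\langle\gamma_1,\gamma_2\rangle^j\,\Ell^{\gamma_1,\gamma_2}(\M^e).$$
In particular $\Ell(\M^d)$ does not depend on $d$.}
\vspace{5pt}

The right hand side is the elliptic genus of the orbifold $\M^e/\Gamma$ with discrete torsion. Taking $e=d$ and moving the trivial pair to the left gives
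$$(|\Gamma|-1)\Ell(\M^d)=\sum_{(\gamma_1,\gamma_2)\ne(1,1)}\langle\gamma_1,\gamma_2\rangle\Ell^{\gamma_1,\gamma_2}(\M^d).$$
Thus the Prym--Narasimhan--Ramanan loci, with their normal bundles, determine the whole elliptic genus of $\M^d$.

Theorem A is a special case of a general statement about the elliptic class $\cEll$, the homology class whose degree is the elliptic genus.

\vspace{5pt}
{\bf Theorem C} (Theorem \ref{th-dual}). {\it Let $f:M\to S$ and $\hat f:\hat M\to S$ be projective morphisms of normal quasi-projective varieties which are dual abelian schemes over a dense open subset of $S$. Assume that $M$ and $\hat M$ have canonical singularities and that their canonical sheaves are pullbacks of line bundles on $S$. Then
$$f_*\cEll(M)=\hat f_*\cEll(\hat M).$$}

No further assumption is made on the singular fibres. The proof has two steps. In the first we write the elliptic class as an integral over a space of real two-dimensional tori lying in the union of the smooth fibres. The integrand depends on a Riemannian metric, but the integral asymptotically does not. For one metric it localizes on a toroidal compactification. In the second step we use another metric, which is flat on the fibres. The integrand is then its own Fourier transform, and Poisson summation exchanges the two fibrations.

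The idea of integrating over the smooth fibres alone comes from \cite{GWZ}. Here Poincar\'e duality on the two-torus takes the place of Tate duality for a local field. The integrand is the one used to prove the localization formula in \cite[Chapter 7]{BGV}. Its fibre integral is a form of Kudla--Millson type \cite{KM}, and closely related sums for torus bundles appear in \cite{BC,BCG}. Lattice sums for elliptic genera of non-compact targets are familiar in physics \cite{HLM}, where our second step would be called $T$-duality. Theorem B comes from an analogue of the transformation law for 't~Hooft fluxes in \cite{VW}. We make no claim about individual Hodge numbers, and topologically non-trivial components are treated only for $\SL(n,\C)$ and $\PGL(n,\C)$.

Section \ref{s-classes} recalls elliptic classes and reduces the problem to toroidal models. The two steps of the proof occupy Sections \ref{s-tori} and \ref{s-duality}. Theorems A and B are proved in Sections \ref{s-langlands} and \ref{s-jacobian}.

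\section{Elliptic classes and toroidal models}\label{s-classes}

Throughout, $\e(x)=e^{2\pi ix}$, the parameter $\tau$ lies in the upper half plane, and $z\in\C$ is generic. Homology of varieties is Borel--Moore homology with complex coefficients. The letters $c$ and $C$ in estimates denote positive constants.

\subsection{The Kronecker function}
Let $\theta$ be the odd Jacobi theta function of $\Z+\tau\Z$. For $n=(n_1,n_2)$ write $\omega(n)=n_1-\tau n_2$. For $a\in(\Q/\Z)^2$ set
$$F(x,y)=\frac{\theta'(0)\,\theta(x-y)}{\theta(x)\,\theta(-y)},\qquad F_a(x,y)=\e(a_2y)F(x+\omega(a),y).$$
Put $K_0=xF$, and $K_a=F_a$ for $a\ne0$. These are power series in $x$ whose coefficients are holomorphic in $y\notin\Z+\tau\Z$. For $k=0,1$ define
$$\Theta^k_a(\epsilon,x,y)=\sum_{n\in a+\Z^2}\e(n_2y)\,\bar\omega^k\,e^{-\epsilon\bar\omega(x+\omega)},\qquad\omega=\omega(n).$$
We need the following form of Kronecker's formula \cite{Weil}.

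\begin{lemma}\label{l-kronecker}
Let $y\in\R\setminus\Z$ and let $|x|$ be small. Then $\Theta^k_a=O(e^{-c/\epsilon})$ as $\epsilon\to0$, while $\Theta^0_a-\delta_{a,0}$ and $\Theta^1_a$ are $O(e^{-c\epsilon})$ as $\epsilon\to\infty$. Moreover
$$\int_0^\infty\Theta^1_a\,d\epsilon=F_a(x,y)-\delta_{a,0}/x.$$
\end{lemma}
\begin{proof}
The estimate at infinity is clear. The estimate at zero holds locally uniformly for $x\in\C$ by Poisson summation, because the character $\e(n_2y)$ is non-trivial.

Let $G_\epsilon(x)=\sum_n\e(n_2y)e^{-\epsilon\bar\omega(x+\omega)}/(x+\omega)$. Since $\partial_\epsilon G_\epsilon=-\Theta_a^1$, the limit $G_0$ exists, and it has the same poles and residues as $F_a$. For $k\in\Z^2$,
$$\e(k_2y)G_\epsilon(x+\omega(k))-G_\epsilon(x)=\epsilon\,\overline{\omega(k)}\int_0^1\sum_n\e(n_2y)e^{-\epsilon(\bar\omega-s\overline{\omega(k)})(x+\omega)}\,ds,$$
which tends to zero by Poisson summation again. So $G_0-F_a$ is an entire function with non-trivial unitary multipliers, hence zero. Finally $G_\epsilon\to\delta_{a,0}/x$ as $\epsilon\to\infty$.
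\end{proof}

\subsection{Elliptic classes}
Let a finite group $W$ act on a smooth variety $Y$, preserving a divisor $\Delta=\sum(1-b_i)E_i$ with simple normal crossings and $b_i\in\Q_{>0}$. We assume that distinct components in one $W$-orbit are disjoint. Let $w=(w_1,w_2)$ be a commuting pair in $W$ and $Z$ a component of the fixed locus $Y^w$. For an equivariant vector bundle, $\Phi^w$ denotes the product of $K_a(x,z)$ over its Chern roots $x$ on $Z$, where $w_\nu$ acts on the corresponding eigenbundle by $\e(a_\nu)$. Define
\begin{equation}\label{eq-ell}
\cEll^w(Y,\Delta)=\sum_Z\Phi^w(T_Y^{\log})\prod_iK_{a_i}(E_i,b_iz)\cap[Z].
\end{equation}
Here $T_Y^{\log}$ is the logarithmic tangent bundle, the product is over the $E_i$ meeting $Z$, and $a_i\in(\Q/\Z)^2$ is the character of $\mathcal O(E_i)|_Z$. The orbifold elliptic class is $|W|^{-1}\sum_w\cEll^w(Y,\Delta)$.

Since $T_Y=T_Y^{\log}+\sum(\mathcal O(E_i)-\mathcal O)$ in equivariant $K$-theory, this is \cite[Definition 3.2]{BL2}, up to a normalizing constant in each homological degree. Components with $b_i=1$ may be added or omitted. If $M$ has canonical singularities, $\cEll(M)$ is the pushforward of $\cEll(M',-K_{M'/M})$ from a log resolution $M'$. We use the birational invariance and the McKay correspondence of \cite[Sections 3 and 5]{BL2} in the following form.

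\begin{theorem}[Borisov--Libgober]\label{th-BL}
Let $(Y,\Delta,W)$ and $(Y',\Delta',W')$ be as above, with $Y,Y'$ projective and both actions effective. If the quotient pairs are crepant birational over a projective variety $\bar S$, then the two orbifold elliptic classes have the same pushforward to $\bar S$.
\end{theorem}

\subsection{Toroidal models}\label{ss-toroidal}
Let $S^\circ$ be a smooth dense open subset of a normal projective variety $\bar S$. Let $P\to S^\circ$ be a torsor under a polarized abelian scheme, induced from a torsor under its $\ell$-torsion for some $\ell\ge3$. Choose a connected \'etale Galois cover $B^\circ\to S^\circ$, with group $W_0$, which trivializes the $\ell$-torsion and this finite torsor. The pullback $A\to B^\circ$ of $P$ is an abelian scheme. Let $W=W_0\times\Gamma$, where $\Gamma$ is a group of $\ell$-torsion sections over $S^\circ$, possibly trivial. Then $W$ acts on $A$ by fibrewise affine maps preserving the polarization and the Gauss--Manin connection.

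Write $\Lambda$ for the local system of first homology groups of the fibres. Put $V=\Lambda\otimes\R$, so that $A=V/\Lambda$. Let $Q$ be the polarization and $h=\|\cdot\|^2$ the Hodge metric on $V$.

The theory of toroidal compactifications provides a $W$-equivariant compactification $f:Y\to B$ of $A\to B^\circ$ over $\bar S$ with the following properties. Both varieties are smooth and projective. Their boundaries $\sum E_i$ and $\sum D_j$ have simple normal crossings, and distinct components in one orbit are disjoint. Every point of $B$ is the centre of a polydisc $U$ with coordinates $t$, meeting only the $D_j=\{t_j=0\}$ with $j$ in a set $J$, on which the following hold.
\begin{itemize}
\item[(T1)] The stabilizer of the centre multiplies each $t_j$, $j\in J$, by roots of unity, and fixes the other coordinates.
\item[(T2)] The local monodromies are $1+N_j$, with $N_jN_{j'}=0$, and the forms $Q(N_jx,x)$ are semidefinite of the same sign. Put $V^t=\sum\im N_j$, which is isotropic, and $\Lambda^t=\Lambda\cap V^t$. The point over $t$ with flat coordinate $x\in V$ has holomorphic coordinate
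\begin{equation}\label{eq-period}
u=p_t(x)-\sum_{j\in J}\frac{\log t_j}{2\pi i}N_jx\ \in\ V^t_\C\oplus\C^s.
\end{equation}
Here $p_t$ is $\R$-linear, is the identity on $V^t$, and is holomorphic in $t\in U$.
\item[(T3)] The covering $V/\Lambda^t\to V/\Lambda$ extends to an unramified covering $\widetilde Y\to f^{-1}(U)$. In the coordinates $(t,u)$, $\widetilde Y$ is the part over $U$ of the product of a vector space and a smooth toric variety with cocharacter lattice $\Z^J\oplus\Lambda^t$. The ray of a lift of $E_i$ has primitive generator $v_i=(k_i,l_i)$, with $0\ne k_i\in\Z^J_{\ge0}$ and $l_i\in\im N(k_i)$. Here $N(k)=\sum k^jN_j$. The coordinate $x$ modulo $\Lambda^t$ is bounded on compact subsets of $\widetilde Y$.
\end{itemize}

To obtain this, take a projective toroidal compactification of the universal abelian scheme of level $\ell$, with cone decompositions invariant under $\Sp(\Lambda)\ltimes\frac1\ell\Lambda$. See \cite[VI.1]{FC}, and \cite[Chapters 6 and 9]{Pink} for arbitrary polarizations. Normalize a normal crossing compactification of $S^\circ$ in $B^\circ$, pull back the cone decompositions, and subdivide them equivariantly. Property (T1) holds because $B$ is log \'etale over the compactification of $S^\circ$. The last assertion of (T3) holds because a set on which $x$ is bounded involves finitely many cones and the deck group acts properly. One base $B$ serves for finitely many torsors at once.

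With $r_j=-\log|t_j|$ and $U$ small, the imaginary part of the period matrix is comparable to $1+\sum r_j|Q(N_j\cdot,\cdot)|$. This gives the usual estimates, in which $|\cdot|$ is a fixed Euclidean norm:
\begin{gather}
\|x\|^2\ge c\Big(|x\bmod V^t|^2+\sum_jr_j|Q(N_jx,x)|\Big),\label{eq-lower}\\
\|N_jx\|^2\le C|x|^2/r_j,\qquad\|x\|\le C|u|.\label{eq-upper}
\end{gather}

By (T3), $T_Y^{\log}$ is an extension of $f^*T_B^{\log}$ by $f^*\mathfrak a$. Here $\mathfrak a$ is the vector bundle on $B$ with fibre coordinate $u$, and it does not change under isogeny. So the essential part of \eqref{eq-ell} is the following.

\begin{definition}
Attach a variable $y_j$ to each $D_j$, and set $y(E_i)=\sum_jk_i^jy_j$. The \textbf{boundary class} of a commuting pair $w$ is
$$\cK^w(Y;y)=f_*\sum_{Z\subset Y^w}\prod_iK_{a_i}(E_i,y(E_i))\cap[Z]\ \in H_*(B^w).$$
It is a meromorphic function of $y$.
\end{definition}

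\subsection{Calabi--Yau fibrations}
By a \textbf{Calabi--Yau abelian fibration} we mean a projective morphism $f:M\to S$ of normal quasi-projective varieties such that $M$ has canonical singularities, $\omega_M$ is the pullback of a line bundle on $S$, and $M$ restricts to a torsor $P$ as above over some $S^\circ$. Two of these are \textbf{isogenous} if the torsors are related by a chain of finite \'etale maps over $S^\circ$.

\begin{proposition}\label{p-reduction}
For such a fibration there are integers $b=(b_j)$, with $b(E_i)>0$ for all $i$, such that
$$f_*\cEll(M)=\frac1{|W_0|}\sum_w\Phi^w(T_B^{\log}\oplus\mathfrak a)\cap\cK^w(Y;bz).$$
The sum is over commuting pairs in $W_0$, and it is pushed forward to $\bar S$ and restricted to $S$. If $M$ is smooth and the action of $\Gamma$ extends to $M$, then for $\gamma\in\Gamma^2$ the same formula, with $\cK^{(w,\gamma)}$ in place of $\cK^w$, computes $f_*\cEll^\gamma(M)$. The same $B$, $W_0$, $\mathfrak a$ and $b$ can be used for finitely many isogenous fibrations.
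\end{proposition}
\begin{proof}
After shrinking $S^\circ$, take a generator $\Omega$ of $f_*\omega_M$ over $S^\circ$. Its divisor on $M$ is $f^*L$ for a Cartier divisor $L$ on $S$. Choose $\bar S\supset S$ so that $L$ extends and $\bar S\setminus S$ supports an effective Cartier divisor. Give every projective variety over $\bar S$ which is birational to $M$ or to $A$ the divisor $\Delta=f^*L-\operatorname{div}\Omega$. These pairs are crepant to each other. Their log discrepancies are positive once we subtract from $L$ a large multiple of the divisor at infinity.

Regard $\Omega$ as a rational section of $\det(T_B^{\log}\oplus\mathfrak a)^{-1}$, and write its divisor on $B$ as $L+\sum b_jD_j$. On $Y$ we get $\Delta=\sum(1-b(E_i))E_i$. The first formula now follows from Theorem \ref{th-BL} and the projection formula.

For the second formula, write $\Gamma$ as a product of cyclic groups. Let each factor act by rotations on a copy of $\PP^1$ with divisor $(1-b')[0]$, using an independent $b'\in\Q_{>0}$ for each factor. Apply Theorem \ref{th-BL} after multiplying both varieties by these lines. A pair of rotations $a$ contributes the factor $F_a(0,b'z)$ if $a\ne0$ and $(\theta'/\theta)(-b'z)$ if $a=0$, plus a term independent of $b'$. The derivatives of these functions of $b'z$ are non-zero and have multipliers $\e(a_2)$, $\e(a_1)$ for the periods $1,\tau$. They are therefore linearly independent, so the identity holds for each $\gamma$ separately.

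Finally, as $M$ has canonical singularities, $f_*\omega_M$ is the sheaf of top forms on $P$ which are square integrable locally over $S$. Isogenies identify these sheaves, so isogenous fibrations can share $\Omega$ and $L$.
\end{proof}

\section{The boundary class as an integral over tori}\label{s-tori}

Fix a commuting pair $w$ in $W$, a component $B'$ of $B^w$, and a closed form $\varphi$ of even degree near $B'$. Let the $y_j$ be real numbers which, together with $1$, are linearly independent over $\Q$. We compute the pairing of $\varphi$ with the part of $\cK^w(Y;y)$ on $B'$.

\subsection{Affine tori}\label{ss-affine}
By (T1), $B'$ is a component of an intersection of divisors $D_j$. Near $B'$ the element $w_\nu$ multiplies $t_j$ by $\e(a^j_\nu)$, and $a^j\ne0$ exactly when $B'\subset D_j$. Let $m=(m_1,m_2)$ be a collection of pairs $m^j\in a^j+\Z^2$. Let $U_m$ be the set of points of $B^\circ$ within a small fixed distance of $B'$ and of each $D_j$ with $m^j\ne0$.

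For $t\in U_m$, the arc $s\mapsto(\e(sm^j_\nu)t_j)$, $0\le s\le 1$, joins $t$ to $w_\nu t$. Let $g_\nu:A_t\to A_t$ be $w_\nu$ followed by parallel transport back along this arc. The affine maps $g_1,g_2$ commute. The linear part $T_\nu$ of $g_\nu$ has unipotent part $1+\sN_\nu$, where $\sN_\nu=N(m_\nu)$. Its semisimple part has finite order, commutes with every $N_j$, and does not depend on $m$. Write
$$V=V_0\oplus V_1,$$
where $V_0$ is the subspace fixed by both semisimple parts and $V_1$ is its $Q$-orthogonal complement.

\begin{definition}
The space $\cT_m$ of \textbf{affine tori} of type $m$ consists of the tuples $(t,x,\alpha_1,\alpha_2)$ with $t\in U_m$, $x\in A_t$ and $\alpha_\nu\in V_0$ such that
\begin{equation}\label{eq-torus}
\sN_1\alpha_2=\sN_2\alpha_1,\qquad g_\nu x=x+(1+\tfrac12\sN_\nu)\alpha_\nu\quad(\nu=1,2).
\end{equation}
\end{definition}

These equations say that $\sigma(s)=x+\sum s_\nu\alpha_\nu+\frac12\sum s_\nu s_{\nu'}\sN_\nu\alpha_{\nu'}$ is a section of the bundle over $T^2=\R^2/\Z^2$ with fibre $A_t$ and monodromies $g_1,g_2$. In particular an affine torus gives a map from $T^2$ to the orbifold $[A/W]$.

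Homotopy classes of sections correspond to commuting pairs of affine lifts of $g_1,g_2$ to $V$, up to conjugation by $\Lambda$. Given such a pair, solve \eqref{eq-torus} in $V$. The $V_1$-component $x_1$ of $x$ must be the unique common fixed point in $V_1$, the $V_0$-component is arbitrary, and $\alpha$ is then determined. Hence the components of the fibre $\cT_{m,t}$ correspond bijectively to homotopy classes of sections. Each is an orbit of $V_0$, acting by $(x+v,\alpha_\nu+\sN_\nu v)$.

Since $\sN_\nu^2=0$, solving these equations introduces bounded denominators. So, after enlarging $\ell$ independently of $m$,
\begin{equation}\label{eq-denominators}
x_1\in\tfrac1\ell\Lambda\qquad\text{and}\qquad\lambda_\nu:=\alpha_\nu-\sN_\nu x\in\tfrac1\ell\Lambda.
\end{equation}
Thus every $\cT_m$ maps by a local diffeomorphism to one fixed finite union of subtorus bundles of $A$. We orient $\cT_m$ by the complex orientation of $B$ and the symplectic orientation of $V_0$.

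Near each $D_j$ choose a smooth section $\partial_j$ of $T_B^{\log}$ which along $D_j$ generates the rotation $t_j\mapsto\e(s)t_j$. Regard it as a real vector field and lift it horizontally. On $\cT_m$ put
$$\vv_\nu=\sum_jm_\nu^j\partial_j+\alpha_\nu,\qquad\vv=\vv_1-\tau\vv_2.$$
A Riemannian metric $\g$ on $A$, extended complex bilinearly, defines a one-form $\eta=\g(\bar\vv,\cdot)$ on $\cT_m$. It also defines the \textbf{energy} $H=\eta(\vv)$, which is comparable to $\g(\vv_1,\vv_1)+\g(\vv_2,\vv_2)$.

From now on let $r_j\ge1$ be a global function equal to $-\log|t_j|$ up to smooth terms, and let $r=\sum r_j$. Let $\chi$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a large parameter $R$ define
\begin{equation}\label{eq-I}
I(\g)=\sum_m\e\Big(\sum_jm^j_2y_j\Big)\int_{\cT_m}\beta\,\chi(r/R^2)\,\varphi\wedge e^{d\eta-H}.
\end{equation}
The weight $\beta$ is the locally constant function obtained by evaluating on the torus a fixed class of finite order in $H^2([A/W],U(1))$. It equals $1$ except in Section \ref{s-jacobian}.

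\subsection{The metrics}
Every point of $Y$ has a neighbourhood which is the isomorphic image of an open subset of some $\widetilde Y$ invariant under the compact torus. Indeed, a deck transformation preserving a torus orbit over the centre of $U$ fixes its cone and the last $s$ coordinates of $u$, so it is trivial. Cover $Y$ by finitely many such \textbf{charts}. In a chart, $E_i$ is defined by a monomial coordinate $\xi_i$, and the cocharacter $v_i$ rotates $\xi_i$ alone.

Choose an invariant bump function in each chart. Using the resulting partition of unity, glue invariant local data to obtain a smooth metric $\g_0$ on $Y$, functions $\rho_i\ge1$, and one-forms $\vartheta_i$. We require that, up to smooth terms, $\rho_i=-\log|\xi_i|$ and $\vartheta_i=d\arg\xi_i/2\pi$. Then $c_i=-d\vartheta_i$ is a smooth form representing $E_i$. Put
$$\g_Y=\g_0+\sum_i\frac{d\rho_i^2+\vartheta_i^2}{\rho_i}.$$
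In a chart this is comparable to the sum of $\sum|d\log\xi_i|^2/\rho_i$ and the Euclidean metric in the other coordinates. Define $\g_B$ on $B^\circ$ by the same formula from the $r_j$, and pull it back to $A$. The flat connection makes $h$ a semidefinite metric on $A$.

Near $E_i$ set $\alpha^i=l_i+N(k_i)x$. By \eqref{eq-period} this is the change of the flat coordinate along a small loop around $E_i$, so it does not depend on the chart.

\begin{lemma}\label{l-short}
The vector $\alpha^i$ and its $V_0$-component have squared Hodge norm at most $C/\rho_i$. Moreover $\g_B+h\le C\g_Y$.
\end{lemma}
\begin{proof}
Both vectors are bounded elements of $\im N(k_i)$, and $r_j\ge c\rho_i$ whenever $k_i^j>0$. So \eqref{eq-upper} gives the first assertion. By \eqref{eq-period}, the vertical part of the rotation field of $v_i$ is $\alpha^i+O(|\xi_i|)$. Hence this field has squared length $O(1/\rho_i)$ for $\g_B+h$. So does the radial field, since the vertical projection is complex linear. The other coordinate fields have bounded length by (T3) and \eqref{eq-upper}.
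\end{proof}

Put $\kappa_0=\pi/\operatorname{Im}\tau$. We move $\g$ along two line segments:
$$R\g_B+\kappa_0h\quad\longrightarrow\quad R(\g_B+h)\quad\longrightarrow\quad R\g_Y.$$

On the region $r\le2R^2$, call a tensor \textbf{moderate} if its coefficients in a frame of $T_Y^{\log}$, and their derivatives of any fixed order along that frame, are bounded by a power of $R$. Call it \textbf{negligible} if they are $O(R^{-k})$ for every $k$. The same words apply to numbers. By \eqref{eq-period} the flat connection, our metrics and their inverses are moderate. So is the volume of the subtorus bundles in this region.

The integrand of \eqref{eq-I} is $e^{-H}$ times a polynomial in $(m,\alpha)$ with moderate coefficients, and $H\ge R^{-C}(|m|^2+|\alpha|^2)$. By \eqref{eq-denominators}, the total contribution of the tori with $H\ge\frac12\sqrt R$ to this or any similar integral is negligible. We add and discard such terms freely. A torus has \textbf{low energy} if $H\le2\sqrt R$.

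\begin{lemma}\label{l-low}
The following hold for tori of low energy when $R$ is large.
\begin{enumerate}
\item The coordinate $t_j$ is negligible if $m^j\ne0$, and $\|\alpha_\nu\|^2\le C\sqrt R$.
\item On the second segment $\alpha_\nu\in V^t$ in every chart, so $n_\nu=(m_\nu,\lambda_\nu)$ is a rational cocharacter. Up to negligible errors, $\vv_\nu$ is the rotation field of $n_\nu$ and $w_\nu x=\exp(n_\nu)x$.
\item The forms $\iota_\vv\varphi$ and $\mathcal L_\vv\eta$ are negligible.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{l-short}, $H\ge c(R\sum|m^j|^2/r_j+\|\alpha_1\|^2+\|\alpha_2\|^2)$. So $r_j\ge c\sqrt R$ if $m^j\ne0$, and (1) follows. On the second segment we even have $\|\alpha_\nu\|^2\le C/\sqrt R$. Then \eqref{eq-lower} and \eqref{eq-denominators} force $\alpha_\nu\in V^t$.

By (1) we commit a negligible error if, for all $j$ with $m^j\ne0$, we replace $\partial_j$ by the exact rotation of $t_j$ and set $t_j=0$ in $p_t$. After this change, \eqref{eq-period} shows that for $\alpha_\nu\in V^t$ the flow of $\vv_\nu$ is $u\mapsto u+s\lambda_\nu$. By \eqref{eq-torus} its time-one map sends $x$ to $w_\nu x$. This proves (2).

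After the same change, $\vv_1$ and $\vv_2$ commute, because $\sN_1\alpha_2=\sN_2\alpha_1$. The flow of $\vv_\nu$ preserves the connection and acts on vertical vectors by $1+s\sN_\nu$. This preserves $Q$ and the coordinate $u$ of a vertical vector, so it preserves $h$. Next, $\iota_{\partial_j}\varphi$ and $\mathcal L_{\partial_j}\g_B$ are $O(|t_j|)$. Finally, by (2), on the second segment $\mathcal L_\vv$ annihilates the invariant data of each chart up to negligible terms, and hence also $\g_Y$. This proves (3).
\end{proof}

\subsection{Independence of the metric}

\begin{proposition}\label{p-independence}
The difference $I(R\g_B+\kappa_0h)-I(R\g_Y)$ is negligible.
\end{proposition}
\begin{proof}
We show that the derivative of $I$ along either segment is uniformly negligible. Put $d_\vv=d-\iota_\vv$, so that $d_\vv\eta=d\eta-H$ and $d_\vv^2=-\mathcal L_\vv$. The derivative of $\varphi\, e^{d_\vv\eta}$ is $d_\vv(\varphi\,\dot\eta\,e^{d_\vv\eta})$, up to terms containing $\iota_\vv\varphi$ or $\mathcal L_\vv\eta$. Insert the factor $\chi(H/\sqrt R)$. The integrand then has compact support in $\bigsqcup\cT_m$. By Lemma \ref{l-low} and Stokes' theorem, it remains to bound
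\begin{equation}\label{eq-boundary}
\sum_m\e\Big(\sum_j m_2^jy_j\Big)\int_{\cT_m}\beta\,d\chi(r/R^2)\wedge\varphi\wedge\dot\eta\wedge e^{d\eta-H}.
\end{equation}

Fix a point $x\in A$ with $R^2\le r\le2R^2$ which is the base point of a torus of low energy. We show that the sum of the integrands over all tori based at $x$ is negligible. Choose $i$ with $\rho_i(x)\ge cR^2$. If $k_i^j>0$ then $r_j\ge cR^2$. By \eqref{eq-denominators}, $Q(N_j\alpha_\nu,\alpha_\nu)$ has bounded denominator. For a torus of low energy it must vanish, by \eqref{eq-lower} and Lemma \ref{l-low}(1). By semidefiniteness, we may restrict the sum to the tori with
\begin{equation}\label{eq-commute}
N(k_i)\alpha_1=N(k_i)\alpha_2=0.
\end{equation}

Let $\alpha^i_0$ be the $V_0$-component of $\alpha^i$. By \eqref{eq-denominators}, $\alpha^i_0-N(k_i)x$ is rational with bounded denominator. Substitution in \eqref{eq-torus} then shows that, for a fixed sufficiently divisible $\ell'$, the group $(\ell'\Z)^2$ acts freely on the tori based at $x$ which satisfy \eqref{eq-commute}, by
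$$(m_\nu,\alpha_\nu)\longmapsto(m_\nu+q_\nu k_i,\ \alpha_\nu+q_\nu\alpha_0^i),\qquad q\in(\ell'\Z)^2.$$
In the fundamental group of $[A/W]$, this multiplies the two generators of the torus by powers of a loop commuting with both. A class of degree two restricts to an alternating bicharacter of the free abelian group on these three loops. So we can choose $\ell'$ so that $\beta$ is constant on orbits. The field $\vv$ becomes $\vv+\omega(q)\uu$, where $\uu=\sum k_i^j\partial_j+\alpha_0^i$.

We claim that $\epsilon:=\g(\uu,\uu)\le C/R$. On the first segment this follows from Lemma \ref{l-short}. On the second it is enough to show that $\alpha^i\in V_0$, since $\uu$ is then the rotation field of $v_i$ up to a negligible error. By Lemma \ref{l-low}(2), $w_\nu x$ is as close to $E_i$ as $x$ is. So $E_i$ meets $w_\nu E_i$, and the two are equal. Hence $\alpha^i$ is $w_\nu$-equivariant. It is also constant along the flow of $\vv_\nu$ from $x$ to $w_\nu x$, by \eqref{eq-commute}. Therefore $T_\nu\alpha^i=\alpha^i$, which proves the claim.

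The sum over an orbit containing a torus of low energy now has the form
$$\sum_{q\in(\ell'\Z)^2}\e(q_2y(E_i))\,\Pi(q)\,e^{-\epsilon|\omega(q)-\omega_0|^2}.$$
Here $\Pi$ is a polynomial of bounded degree with moderate coefficients, and $\omega_0$ and $1/\epsilon$ are moderate. Since $y(E_i)$ is irrational, Poisson summation bounds this by $R^Ce^{-c/\epsilon}$, which is negligible. The number of such orbits is moderate. So \eqref{eq-boundary} is negligible.
\end{proof}

\subsection{Localization}

\begin{proposition}\label{p-localization}
If $\beta=1$, then $I(R\g_Y)$ differs negligibly from the pairing of $\varphi$ with the part of $\cK^w(Y;y)$ on $B'$.
\end{proposition}
\begin{proof}
We first describe the tori of low energy. The cocharacters $n_\nu$ of Lemma \ref{l-low} have bounded denominators. The local form of $\g_Y$ therefore forces $n_\nu=\sum n_\nu^iv_i$, with $\rho_i\ge c\sqrt R$ whenever $n^i\ne0$. So $x$ is negligibly close in $Y$ to $w_\nu x$, and hence lies near $Y^w$. By a partition of unity we may work near one point of a component $Z$ of $Y^w$. Let $\mathcal I$ index the divisors $E_i$ through that point, and let $\mathcal I'=\{i\in\mathcal I:a_i\ne0\}$. Comparing the arguments of $\xi_i$ in $w_\nu x$ and $\exp(n_\nu)x$ gives $n^i\in a_i+\Z^2$.

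Conversely, take any $n^i\in a_i+\Z^2$ for $i\in\mathcal I$. Lift $w_\nu$ to $\widetilde Y$ so that it fixes the chosen point. Let $\gamma_\nu$ be this lift followed by the time $-1$ flow of $\sum m_\nu^j\partial_j+\lambda_\nu+\sN_\nu x$, with $\partial_j$ the exact rotation. The time-one flow of an integral cocharacter is the identity, so $\gamma_\nu$ does not depend on $n$. The lifts of $w_1,w_2$ fix the rays $v_i$, so they commute with these flows. Thus $\gamma_1,\gamma_2$ are commuting fibrewise affine maps of finite order, whose linear parts are the semisimple parts of $T_1,T_2$. At a common fixed point the vectors $\lambda_\nu+\sN_\nu x$ are invariant, so they lie in $V_0$. Hence the tori with cocharacters $n$ are exactly the common fixed points of $\gamma_1$ and $\gamma_2$.

Now set $t_j=0$ in $p_t$ for those $j$ with $k_i^j>0$ for some $i\in\mathcal I'$. On the low energy region this is a negligible change of the coordinate $u$. The fact that $w_\nu$ is holomorphic is an identity which is polynomial in the $\log t_j$, so it survives this specialization. The flow of $\sum_{i\in\mathcal I'}a_{i,\nu}v_i$ becomes an exact rotation. In the new coordinates $\gamma_\nu$ is therefore holomorphic, also along the boundary. It agrees with $w_\nu$ on $\bigcap_{i\in\mathcal I'}E_i$, and it fixes each $d\xi_i$ at the chosen point. So the common fixed locus is a complex submanifold $\mathcal Z$, transverse to the strata, with $\mathcal Z\cap\bigcap_{i\in\mathcal I'}E_i=Z$. Its complex orientation is the chosen one.

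We turn to the integrand. Put $\epsilon_i=R/\rho_i$. Contracting a smooth covariant tensor with the rotation field of $v_i$ gives $O(|\xi_i|)$. So, up to negligible terms on the low energy region,
$$\eta=\sum_{i\in\mathcal I}\epsilon_i\,\overline{\omega(n^i)}\,\vartheta_i,\qquad H=\sum_{i\in\mathcal I}\epsilon_i|\omega(n^i)|^2.$$
Also $\sum m_2^jy_j=\sum n_2^iy(E_i)$. After summing over $n$, we must integrate over $\mathcal Z$ the form
$$\varphi\wedge\prod_{i\in\mathcal I}\big(\Theta^0_i+\Theta^1_i\,d\epsilon_i\wedge\vartheta_i\big),\qquad\Theta_i^k=\Theta^k_{a_i}(\epsilon_i,c_i,y(E_i)).$$
The cutoff $\chi(r/R^2)$ can be dropped, because $\Theta^k_i=O(e^{-c\rho_i/R})$ for $\rho_i\ge R$ by Lemma \ref{l-kronecker}.

Expand the product, and consider the term in which $\Theta_i^1$ is chosen for $i$ in a subset $\mathcal J$. For $i\notin\mathcal J$, the other factors are smooth in $\xi_i$, so the top degree part is $O(|\xi_i|)$ in the logarithmic frame. We replace $\Theta_i^0$ by $\delta_{a_i,0}$. For $i\in\mathcal J$ we replace all smooth data by their restrictions to $\xi_i=0$. By Lemma \ref{l-kronecker}, each error carries a factor $e^{-\rho_i-cR/\rho_i}$, so its integral is negligible. Only the terms with $\mathcal J\supset\mathcal I'$ survive. Integrating over $\epsilon_i$ and $\arg\xi_i$ for $i\in\mathcal J$, we obtain
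$$\sum_{\mathcal J\supset\mathcal I'}\ \int_{Z\cap\bigcap_{i\in\mathcal J}E_i}\varphi\wedge\prod_{i\in\mathcal J}\Big(F_{a_i}(c_i,y(E_i))-\frac{\delta_{a_i,0}}{c_i}\Big).$$
Since $K_0=1+x(F-1/x)$, the sum of these expressions over the partition of unity is $\sum_Z\int_Z\varphi\prod_iK_{a_i}(E_i,y(E_i))$.
\end{proof}

\section{Dual fibrations}\label{s-duality}

\subsection{The Fourier transform}
We now take $\g=R\g_B+\kappa_0h$ and integrate along the fibres of $\cT_m\to U_m$. Write $\alpha=\alpha_1-\tau\alpha_2$ and $\sN=\sN_1-\tau\sN_2$, and let $dx$ be the $V_0$-valued connection form. Then $\eta$ is the sum of a form pulled back from $U_m$ and of $\kappa_0h(\bar\alpha,dx)$.

After the negligible change made in the proof of Lemma \ref{l-low}, the semisimple parts of $T_1,T_2$ are complex linear, so $V_0$ is a complex subspace. Using the polar decomposition of $Q$ with respect to $h|_{V_0}$, we may therefore alter $h|_{V_0}$ negligibly so that $Q=h(\cdot,\sJ\,\cdot)$ on $V_0$, with $\sJ$ an orthogonal complex structure. Write $\nabla h=h(\cdot,\Xi\,\cdot)$. Since $Q$ is flat, $\Xi=-\sJ\nabla\sJ$, which anticommutes with $\sJ$.

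As $d\bar\alpha=\bar\sN\,dx$, the factor of $e^{d\eta-H}$ which does not come from $U_m$ is
\begin{equation}\label{eq-gaussian}
\exp\Big(\kappa_0\big(h(\bar\alpha,\Xi\,dx)+h(\bar\sN\,dx,dx)-h(\bar\alpha,\alpha)\big)\Big).
\end{equation}
Let $\Psi(\alpha)$ be the coefficient in \eqref{eq-gaussian} of the Liouville form of $V_0$. It is a Schwartz function on $V_0^2$ with values in forms on $U_m$, and it does not involve the lattice $\Lambda$. The fibre integral is $\int\Psi\,d\mu$, where $\mu$ is the image in $V_0^2$ of the Liouville measure on the components of $\cT_{m,t}$.

Define the Fourier transform on $V_0^2$ using the Liouville measure and the kernel $\e((\alpha,\alpha'))$, where
$$(\alpha,\alpha')=Q(\alpha_1,\alpha_2')-Q(\alpha_2,\alpha_1').$$

\begin{lemma}\label{l-psi}
$\widehat\Psi=\Psi$.
\end{lemma}
\begin{proof}
We have $2\pi i(\alpha,\alpha')=\kappa_0(h(\alpha,\sJ\bar\alpha')-h(\bar\alpha,\sJ\alpha'))$. By the choice of $\kappa_0$, the Gaussian $e^{-\kappa_0h(\bar\alpha,\alpha)}$ has integral $1$. Completing the square, the transform of \eqref{eq-gaussian} has exponent $\kappa_0$ times
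$$h(\sJ\bar\alpha',\Xi\,dx-\sJ\alpha')+h(\bar\sN\,dx,dx)=h(\bar\alpha',\Xi\sJ\,dx)+h(\bar\sN\,dx,dx)-h(\bar\alpha',\alpha').$$
The middle term involves only the skew part of $\bar\sN$. This commutes with $\sJ$, since $\sN_\nu$ lies in the symplectic Lie algebra. So the transform is \eqref{eq-gaussian} with $dx$ replaced by $\sJ\,dx$, and $\det\sJ=1$.
\end{proof}

Suppose now that $W$ preserves the zero section, and write $\mu=\mu_\Lambda$. Let $\Lambda^\vee\subset V$ be the dual lattice with respect to $Q$, so that the dual abelian scheme is $V/\Lambda^\vee$.

\begin{lemma}\label{l-mu}
$\widehat{\mu_\Lambda}=\mu_{\Lambda^\vee}$.
\end{lemma}
\begin{proof}
Write $H^i$ for the cohomology of $T^2$ with local coefficients. The complex $V_0\to V_0^2\to V_0$, with maps $v\mapsto(\sN_1v,\sN_2v)$ and $\alpha\mapsto\sN_1\alpha_2-\sN_2\alpha_1$, computes $H^*(V)$. Its cocycles and coboundaries are annihilators of each other under $(\ ,\ )$, which induces the cup product on $H^1(V)$.

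By Section \ref{ss-affine} the components of $\cT_{m,t}$ are indexed by $H^1(\Lambda)$, and each is a copy of $V_0/H^0(\Lambda)$. Fix Lebesgue measures on the $H^i(V)$. Then
$$\mu_\Lambda=|H^1(\Lambda)_\tors|\,\covol H^0(\Lambda)\sum_{\lambda\in H^1(\Lambda)/\tors}\delta_\lambda,$$
where $\delta_\lambda$ is a Lebesgue measure on the cocycles of class $\lambda$, normalized independently of $\lambda$ and $\Lambda$.

By Poincar\'e duality, $H^i(\Lambda^\vee)$ and $H^{2-i}(\Lambda)$ are dual lattices modulo torsion, and $|H^1(\Lambda^\vee)_\tors|=|H^2(\Lambda)_\tors|$. Poisson summation therefore gives $\widehat{\mu_\Lambda}=c(\Lambda)\mu_{\Lambda^\vee}$, where
$$c(\Lambda)=c_0\prod_{i=0}^2\Big(\frac{\covol H^i(\Lambda)}{|H^i(\Lambda)_\tors|}\Big)^{(-1)^i}$$
and $c_0>0$ does not depend on $\Lambda$. The groups $H^i(\Lambda)$ are computed by a complex $\Lambda\to\Lambda^2\to\Lambda$. The determinant of a complex is that of its cohomology, so the product above is a constant times $(\covol\Lambda)^{1-2+1}=1$. Hence $c(\Lambda)=c(\Lambda^\vee)$. Fourier inversion gives $c(\Lambda)c(\Lambda^\vee)=1$, so $c(\Lambda)=1$.
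\end{proof}

\subsection{Equality of elliptic classes}

\begin{theorem}\label{th-dual}
Let $f:M\to S$ and $\hat f:\hat M\to S$ be Calabi--Yau abelian fibrations which are dual abelian schemes over a dense open subset of $S$. Then $f_*\cEll(M)=\hat f_*\cEll(\hat M)$ in $H_*(S)$.
\end{theorem}
\begin{proof}
The polarization makes the two fibrations isogenous. Take toroidal models $Y$ and $\hat Y$ over the same $B$. By Lemmas \ref{l-psi} and \ref{l-mu},
$$\int\Psi\,d\mu_\Lambda=\int\Psi\,d\mu_{\Lambda^\vee}$$
for every $m$ and $t$. So the integrals $I(R\g_B+\kappa_0h)$ for the two fibrations differ negligibly. Let $R\to\infty$. Propositions \ref{p-independence} and \ref{p-localization} give $\cK^w(Y;y)=\cK^w(\hat Y;y)$ for every $w$ and for a dense set of real $y$. Both sides are meromorphic in $y$ and regular at $y=bz$. The theorem follows from Proposition \ref{p-reduction}.
\end{proof}

\section{Higgs bundles for Langlands dual groups}\label{s-langlands}

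Suppose that $\C^*$ acts on a Calabi--Yau abelian fibration $M\to S$. Using an equivariant resolution and equivariant Chern roots in \eqref{eq-ell} gives the equivariant elliptic class, as in \cite{Waelder}. For $k\ge1$ put
$$M_k=(M\times(\C^{k+1}\setminus0))/\C^*,$$
and define $S_k$ likewise. Then $M_k\to S_k$ is again a Calabi--Yau abelian fibration. Its elliptic class is the one induced by the equivariant class of $M$, multiplied by the invertible factor $\Phi(T_{\PP^k})$. So an identity between equivariant classes on $S$ follows from the ordinary identities on all the $S_k$.

If $S$ is an affine space with positive weights, then $f_*\cEll(M)$ is a power series in the equivariant parameter times $[S]$. The \textbf{equivariant elliptic genus} $\Ell(M)$ is this series divided by the equivariant Euler class of $S$. Equivalently, it is given by the localization formula on a resolution, whose fixed locus is compact. We define $\Ell^\gamma(M)$ in the same way.

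\begin{theorem}\label{th-G}
Let $G$ be a connected semisimple complex group and let $g\ge2$. The equivariant elliptic classes of $\M(G)$ and $\M(G^\vee)$ have the same pushforward to the Hitchin base. In particular $\Ell(\M(G))=\Ell(\M(G^\vee))$.
\end{theorem}
\begin{proof}
The variety $\M(G)$ is normal, irreducible and quasi-projective, and the Hitchin map is proper \cite{dCFFM}. It has symplectic singularities. This follows from the corresponding theorem for character varieties \cite[Section 7]{HSS} and Simpson's isosingularity theorem \cite[Section 10]{Simpson}. In particular its singularities are canonical and its canonical sheaf is trivial.

An invariant form on the Lie algebra identifies the two Hitchin bases equivariantly. By Donagi--Pantev \cite{DP}, over the complement of the discriminant $\M(G)$ and $\M(G^\vee)$ are dual abelian schemes, with Hitchin sections as origins. These sections are $\C^*$-equivariant. The duality and the polarizations are then equivariant too, because homomorphisms of abelian schemes are rigid and $\C^*$ is connected. So Theorem \ref{th-dual} applies to $\M(G)_k$ and $\M(G^\vee)_k$ for every $k$.
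\end{proof}

\section{Action of the \texorpdfstring{$n$}{n}-torsion of the Jacobian}\label{s-jacobian}

In this section $n\ge2$ is the rank, $\zeta=\e(1/n)$, and $\Gamma=H^1(X,\Z/n)$ is the $n$-torsion of the Jacobian. Fix $x_0\in X$.

\subsection{Prym torsors and fluxes}
Over the locus of smooth spectral curves $p:\Sigma\to X$ in the Hitchin base $\cA$, let
$$P^d=\{L\in\Pic\Sigma:\Nm L\cong\mathcal O(dx_0)\}.$$
This is a torsor under the Prym variety $P^0$, and $\Gamma$ acts freely on it. For $d$ prime to $n$, the spectral correspondence and a choice of theta characteristic identify $P^d$ with the restriction of the holomorphic symplectic manifold $\M^d$; see \cite{HT}. The map
\begin{equation}\label{eq-isogeny}
L\longmapsto L^n\otimes p^*(\Nm L)^{-1}
\end{equation}
from $P^d$ to $P^0$ is finite \'etale, and its zero fibre is a torsor under $P^0[n]$ inducing $P^d$. So the $\M^d$ are isogenous Calabi--Yau abelian fibrations. We let $Q$ be the restriction of the principal polarization of the Jacobian of $\Sigma$.

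Pass to the finite-dimensional approximations of Section \ref{s-langlands}, and choose $\bar S$ so that it maps to the projective space used there. Take toroidal models $Y^d$ of $P^d$, for $0\le d<n$, over one base $B$. Fix a commuting pair $w$ in $W_0$, and fix $B'$, $\varphi$ and $y$ as in Section \ref{s-tori}.

Given $m$ and $t\in U_m$, the corresponding torus in the base lies over a small ball of the projective space. We may thus regard it as a map $T^2\to\cA$. The spectral curves over it form a closed four-manifold $\boldsymbol\Sigma$, with a map $p:\boldsymbol\Sigma\to X\times T^2$ of degree $n$. The vertical canonical bundle is $p^*K_X^n$, so $\boldsymbol\Sigma$ is spin and its intersection form is even.

The disjoint union of the $P^d/\Gamma$ is $\Pic\Sigma/p^*\Pic X$. Since $p^*$ is injective on $H^2(T^2,H^1(X,\Z))$, every section of this bundle over $T^2$ lifts to $\Pic\Sigma$, and then to a line bundle on $\boldsymbol\Sigma$. Taking first Chern classes identifies the homotopy classes of sections with
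$$\mathbb H=H^2(\boldsymbol\Sigma,\Z)/p^*H^2(X\times T^2,\Z).$$
An affine torus in $P^d$ for the pair $(w,\gamma)$ thus has a class $c\in\mathbb H$. Its \textbf{flux} is
$$v=p_*c=(d,\gamma,k)\in H^2(X\times T^2,\Z/n)\cong\Z/n\oplus\Gamma^2\oplus\Z/n.$$
The entry $k$ is the degree modulo $n$ of $p_*L$ on $\{x_0\}\times T^2$. It is the value on the torus of a class in $H^2(P^d/\Gamma,\Z/n)$, namely the obstruction to lifting the universal $\PGL(n,\C)$-bundle at $x_0$ to $\SL(n,\C)$. So every power of $\zeta^k$ is a permitted weight $\beta$ in \eqref{eq-I}.

The intersection form of $X\times T^2$ is a sum of $2g+1$ hyperbolic planes. It gives a quadratic form
$$\sq(v)=\tfrac12v^2=dk+\sq(\gamma)\in\Z/n,\qquad\text{where}\quad\zeta^{\sq(\gamma)}=\langle\gamma_1,\gamma_2\rangle^{\pm1}$$
with a sign fixed by conventions. Let $c^\perp=c-\frac1np^*p_*c$. This lies in the orthogonal complement of $p^*H^2(X\times T^2,\R)$, which is $H^1(T^2,V)$ with the form $\pm(\ ,\ )$. By \eqref{eq-isogeny}, $c^\perp$ is the class of the cocycle $\alpha$. For integral classes on $\boldsymbol\Sigma$ we have
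\begin{equation}\label{eq-split}
c\cdot c'=c^\perp\cdot c'^\perp+\tfrac1n\,p_*c\cdot p_*c'.
\end{equation}

Let $I_v$ be the part of $I(R\g_B+\kappa_0h)$, with $\beta=1$, coming from the tori of flux $v$.

\begin{lemma}\label{l-flux}
Up to negligible errors,
\begin{enumerate}
\item $I_v=0$ unless $\sq(v)=0$;
\item $I_v=n^{-2g-1}\sum_{v'}\zeta^{v\cdot v'}I_{v'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Apply Proposition \ref{p-independence} to all powers of $\zeta^k$. It shows that $I_v$ may be computed with the metric $R\g_Y$. By Lemma \ref{l-low}(2), a torus of low energy then has $\alpha_1,\alpha_2$ in the isotropic subspace $V^t$. So $(c^\perp)^2=0$. By \eqref{eq-split}, $(p_*c)^2=nc^2$, and this is divisible by $2n$.

(2) Fix $m$ and $t$, and let $\mu_v$ be the measure on $V_0^2$ given by the tori of flux $v$. These tori form a covering of degree $|\Gamma|$ of the affine tori of flux $v$ in $P^d/\Gamma$. So $\mu_v$ is the sum of the measures $\delta_{c^\perp}$ over the $c\in\mathbb H$ with $p_*c=v$, times a constant independent of $v$. We claim that
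\begin{equation}\label{eq-fourier}
\widehat{\mu_v}=C\sum_{v'}\zeta^{\pm v\cdot v'}\mu_{v'}
\end{equation}
for all $v$, with a fixed sign and a fixed $C>0$.

The classes $c^\perp$ of flux zero form the lattice $\ker p_*$ modulo torsion. Since the intersection form of $\boldsymbol\Sigma$ is unimodular, the dual lattice consists of all the $c^\perp$. So Poisson summation gives \eqref{eq-fourier} for $v=0$. If $v=p_*c$, then $\mu_v$ is the translate of $\mu_0$ by $c^\perp$, and \eqref{eq-fourier} follows from \eqref{eq-split}.

If $v$ is not in the image of $p_*$, then $\mu_v=0$. Choose an integral class $v_0$ which is orthogonal modulo $n$ to that image but not to $v$. By unimodularity, $p^*v_0=nc_0$ modulo torsion for some $c_0$. Then $c_0^\perp=0$ and $p_*c_0=v_0$, so $\mu_{v'+v_0}=\mu_{v'}$ for all $v'$. Hence the right hand side of \eqref{eq-fourier} also vanishes.

Applying \eqref{eq-fourier} twice gives $C^2n^{4g+2}=1$. Now integrate $\Psi$ and use Lemma \ref{l-psi}. The sign is immaterial, because $\Psi$ is even and $\mu_{-v}$ is the reflection of $\mu_v$.
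\end{proof}

\subsection{The elliptic Hausel--Thaddeus identity}

\begin{theorem}\label{th-SL}
Let $d,e,j$ be prime to $n$. Then
$$\Ell(\M^d)=\frac1{|\Gamma|}\sum_{\gamma_1,\gamma_2\in\Gamma}\langle\gamma_1,\gamma_2\rangle^j\,\Ell^{\gamma_1,\gamma_2}(\M^e).$$
\end{theorem}
\begin{proof}
We compute modulo negligible terms. Let $\cK(d,\gamma)$ be the pairing of $\varphi$ with the part of $\cK^{(w,\gamma)}(Y^d;y)$ on $B'$. Propositions \ref{p-independence} and \ref{p-localization} and Lemma \ref{l-flux}(1) give, for $d$ prime to $n$,
$$\cK(d,\gamma)=\sum_kI_{(d,\gamma,k)}=I_{(d,\gamma,-\sq(\gamma)/d)}.$$
Take $v=(d,0,k)$ in Lemma \ref{l-flux}(2), multiply by $\zeta^{-ek}$ and sum over $k$. On the left only $k=0$ contributes, and on the right only the fluxes of degree $e$. Thus
\begin{equation}\label{eq-HT}
\cK(d,0)=n^{-2g}\sum_{\gamma\in\Gamma^2}\zeta^{-d\sq(\gamma)/e}\,\cK(e,\gamma).
\end{equation}

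Next let $\sq(v)=0$, and let $a$ be a unit modulo $n$. By Lemma \ref{l-flux}(1) we may insert the factor $\zeta^{a\sq(v')}$ in Lemma \ref{l-flux}(2). Apply (2) once more and evaluate the Gauss sum, which equals $n$ for each hyperbolic plane. This gives
$$I_v=n^{-4g-2}\sum_{v',v''}\zeta^{(v+v'')\cdot v'+a\sq(v')}I_{v''}=n^{-2g-1}\sum_{v''}\zeta^{-\sq(v+v'')/a}I_{v''}=I_{-v/a}.$$
The last step uses $\sq(v+v'')=v\cdot v''$ when $\sq(v'')=0$. Hence $\cK(d,0)$ does not depend on the unit $d$. So the exponent $-d/e$ in \eqref{eq-HT} may be replaced by any unit.

The numbers $\cK(d,\gamma)$ do not depend on $R$, so these identities between them are exact. They hold for all $w$, $B'$ and $\varphi$, and for a dense set of real $y$. They therefore hold for the boundary classes, identically in $y$. Proposition \ref{p-reduction} and the approximation of Section \ref{s-langlands} complete the proof.
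\end{proof}

\end{document}
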